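# Conforming finite element spaces need exponential degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonconforming elements solve elliptic problems of order $2m$ on simplicial meshes in $\mathbb R^n$ with polynomial degree at most $2m-1$. The known conforming elements have degree $2^n(m-1)+1$. We prove that exponential growth is unavoidable for every conforming space of piecewise polynomials, however it is constructed. For $n\ge3$ and $r\ge1$ there are shape-regular, quasi-uniform meshes on which $C^r$ splines of degree at most $2^{n-2}\lfloor(3r+1)/2\rfloor$ approximate asymptotically no better than a single polynomial. Conversely, degree $2^{n-2}(3r+1)+1$ gives the optimal order in every $L^p$ on every shape-regular mesh. For $C^1$ splines on Alfeld splits the threshold is exactly $2^{n-1}+1$.

## 1. Introduction

For a triangulation $\mathcal T$ of a domain in $\mathbb R^n$, let $S_d^r(\mathcal T)$ be the space of $C^r$ functions whose restriction to each simplex lies in $P_d$, the polynomials of degree at most $d$. With $r=m-1$, it contains every $H^m$-conforming space of piecewise polynomials of degree at most $d$ on $\mathcal T$. We ask how large $d$ must be for these spaces to converge on all shape-regular meshes. Throughout,
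$$r\ge1,\qquad s=r+1,\qquad \rho=\lfloor(3r+1)/2\rfloor .$$

### Previous results

*Nonconforming elements.* Wang and Xu [20] use degree $m$ when $m\le n$. Li and Wu [16] use degree $m+\lceil m/n\rceil-1$ for all $m$ and $n$.

*Conforming spaces in any dimension.* The best known sufficient degree is $2^nr+1$. Alfeld, Schumaker and Sirvent [2] constructed local bases in this range. Hu, Lin and Wu [11] constructed finite elements, extending Ženíšek [21]. On Alfeld splits, Lin, Speleers and Wu [17] constructed elements of lower degree. For $r=1$ their degree is $2^{n-1}+1$, which extends Alfeld's quintic element [1].

*Dimensions two and three.* In the plane, $d\ge3r+2$ gives the optimal order [6, 8], and this is sharp [7]. For $d\le\rho$, convergence fails on the three-direction mesh [5]. For $n=3$, Lai [13] obtained the optimal order in $L^\infty$ for $d\ge6r+3$. His survey [14, §2.3] lists the $L^p$ case as open and notes that little is known in lower degree.

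*Necessity of exponential degree.* Hu, Lin, Wu and Yuan [12] proved that a superspline space can be realized by a Ciarlet element only if $d\ge2^nr+1$. This restricts a method of construction and does not bound approximation power. In the plane, for example, it requires degree $4r+1$ although $3r+2$ suffices for optimal approximation. We know of no earlier result that excludes convergent conforming spaces of degree polynomial in $n$ and $r$.

### New results

Let $\Omega=(0,1)^n$. A *mesh sequence* is a family $(\mathcal T_h)$, $h=1,\frac12,\frac13,\dots$, of triangulations of $\overline\Omega$. It is *regular* if all its $n$-simplices have diameter at most $Ch$ and inradius at least $h/C$.

A mesh sequence *locks in degree $d$* if, for small $h$, there are sets $Z_h\subset\Omega$ such that

- every point of $\Omega$ is within $Ch$ of $Z_h$, and
- every $f\in S_d^r(\mathcal T_h)$ coincides on $Z_h$ with a single polynomial in $P_d$.

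The *Alfeld split* $\mathcal T^A$ is obtained by dividing each $n$-simplex of $\mathcal T$ into $n+1$ simplices at its barycenter.

**Theorem 1.** *Let $n\ge3$. There is a regular mesh sequence $(\mathcal T_h)$ with the following properties.*

**(a)** *It locks in every degree $d\le2^{n-2}\rho$. For such $d$ there is $c>0$ such that*
$$\lim_{h\to0}\operatorname{dist}_{L^\infty}\big(u,S_d^r(\mathcal T_h)\big)=\operatorname{dist}_{L^\infty}(u,P_d)\quad\text{for all }u\in C(\overline\Omega),\tag{1}$$
$$\liminf_{h\to0}\operatorname{dist}_{L^1}\big(u,S_d^r(\mathcal T_h)\big)\ge c\operatorname{dist}_{L^1}(u,P_d)\quad\text{for all }u\in L^1(\Omega).\tag{2}$$

**(b)** *There is $\delta>0$ such that (a) remains true when the interior vertices are moved arbitrarily by at most $\delta h$. Statement (a) also holds for $(\mathcal T_h^A)$.*

**(c)** *Let $1\le j\le n-2$. Every sequence of refinements of the $\mathcal T_h$ that subdivides no face of dimension at most $j$ locks in every degree $d\le2^jr$.*

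On these meshes, no $H^m$-conforming method of degree at most $2^{n-2}\lfloor(3m-2)/2\rfloor$ converges to a non-polynomial solution, even in $L^1$. The elements of [16] converge on the same meshes. By (b), the failure is not caused by singular geometry. By (c), any macro-element scheme whose degree is to be polynomial in $n$ must subdivide faces of dimension $O(\log n)$.

**Theorem 2.** *Let $n\ge2$ and $d\ge2^{n-2}(3r+1)+1$. Let $\mathcal T$ triangulate a bounded Lipschitz polyhedral domain. There is a linear operator $Q:L^1\to S_d^r(\mathcal T)$ such that*
$$|u-Qu|_{W^{k,p}(T)}\le Ch_T^{\,l-k}|u|_{W^{l,p}(\omega_T)},\qquad 0\le k\le l\le d+1,\quad1\le p\le\infty .\tag{3}$$
*Here $T$ is any $n$-simplex of $\mathcal T$, $h_T$ is its diameter, and $\omega_T$ is the union of the simplices meeting $T$. The constant depends only on $n$, $d$ and the shape regularity of $\mathcal T$.*

For $n\ge4$ and $r\ge2$ this lowers the known sufficient degree. For $n=3$ it settles the $L^p$ question of [14] for $d\ge6r+3$.

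Let $d_{\rm conv}$ be the least $d$ such that $\operatorname{dist}_{L^1}(u,S^r_d(\mathcal T_h))\to0$ for all smooth $u$ and all regular mesh sequences. Let $d_{\rm opt}$ be the least $d$ for which this distance is always $O(h^{d+1})$. For $n\ge3$ the two theorems give
$$\boxed{\;2^{n-2}\Big\lfloor\frac{3r+1}{2}\Big\rfloor<d_{\rm conv}\le d_{\rm opt}\le2^{n-2}(3r+1)+1.\;}$$
Both thresholds therefore have order $2^nr$, with absolute constants. For $C^1$ splines on Alfeld splits we find the exact value.

**Theorem 3.** *Let $n\ge3$. The following are equivalent.*

1. *$\operatorname{dist}_{L^1}(u,S_d^1(\mathcal T_h^A))\to0$ for all smooth $u$ and all regular mesh sequences.*
2. *For every $\mathcal T$ as in Theorem 2 there is a linear operator $Q:L^1\to S_d^1(\mathcal T^A)$ satisfying (3), with derivatives taken piecewise.*
3. *$d\ge2^{n-1}+1$.*

Thus no conforming space of lower degree can replace the $C^1$ elements of [1, 17] on general Alfeld meshes.

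### Idea of the lower bound

Two jets of order $\kappa$ at the ends of an edge overdetermine a polynomial of degree $2\kappa$ on that edge. This is the classical obstruction used in [12]. We show that along the edges of a *complete graph* these constraints force all vertex values to come from one polynomial.

Applied in the link of a vertex, this conclusion produces a jet of order $2\kappa$ along prescribed edges at that vertex. The argument can then be repeated one dimension higher, so the degree doubles with each dimension. The reduction to links and the analogy with rigid frameworks also appear in [3].

## 2. Conventions

A *fan* in a real vector space $V$ is a set of simplicial cones, closed under taking faces, any two of which meet in a common face. We fix a generator of each ray and call it a *vertex*. Cones with two and three vertices are *edges* and *triangles*. Cones of codimension one are *walls*. The cone spanned by the vertices of $\sigma$ and $\eta$ is $\sigma*\eta$.

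A subfan $K\subset K'$ is *induced* if every cone of $K'$ with all its vertices in $K$ belongs to $K$. This relation is transitive. The *link* $K/\sigma$ is the fan in $V/\operatorname{span}\sigma$ formed by the images of the cones containing $\sigma$.

We regard a simplicial complex in $\mathbb R^n$ as a fan in $\mathbb R^{n+1}$ by coning over $\mathbb R^n\times\{1\}$. Then $P_d$ becomes the space of forms (homogeneous polynomials) of degree $d$.

Fans are finite, with one exception. A *periodic complex* is a locally finite simplicial complex in $\mathbb R^n$ that is invariant under $10\mathbb Z^n$ and whose simplices have diameter less than $2$. A finite fan is *complete* if it covers $V$. A periodic complex is complete if it covers $\mathbb R^n$.

A *spline of degree $d$* on a complete fan or a triangulation is a $C^r$ function that is a form of degree $d$ on each maximal cone. Equivalently, the forms on the two sides of each interior wall differ by a multiple of $\ell^s$, where $\ell=0$ is the equation of the wall.

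We use the following fact twice:

$$\text{A nonzero polynomial in $z$ with at most $N$ monomials cannot vanish to order $N$ at $z=1$.}\tag{4}$$

Indeed, applying $(z\,d/dz)^i$ for $0\le i<N$ gives a Vandermonde system for the coefficients.

## 3. The doubling argument

In a three-dimensional fan, to *split* a triangle means to divide it into three triangles at an interior ray. A fan is *stacked* if it is obtained by successive splits from a complete fan with four rays. The first lemma rests on the classical supersmoothness of the Clough–Tocher split [15].

**Lemma 4.** *A spline of degree at most $\rho$ on a stacked fan is a single form.*

*Proof.* Consider a ray that lies in exactly three triangles. The three walls through it span distinct planes, whose equations can be written as $x$, $z$ and $z-x$. The jumps across them sum to zero:
$$x^sA+z^sB+(z-x)^sC=0 .$$
By expanding in powers of a third coordinate, we may assume that $A,B,C$ are forms in $x,z$ of degree $k\le\rho-s$. Then $2(k+1)\le s$.

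Set $x=1$. The polynomial $A+z^sB$ has at most $s$ monomials and vanishes to order $s$ at $1$, so it is zero by (4). Since $k<s$, we get $A=B=C=0$.

The three pieces around the ray therefore coincide, and the splits can be undone one at a time. In the initial fan every ray lies in exactly three triangles, so all pieces coincide. ∎

Fix $D=2^{n-2}\rho$. A set of vectors is *unisolvent* if no nonzero form of degree $D$ vanishes on it. The same then holds in all lower degrees.

**Definition.** For sets of vertices of a fan $K$, define recursively:

- Every set is *$0$-braced*.
- For $j\ge1$, a finite set $Y$ is a *$j$-clique* if any two of its vertices span an edge of $K$ and, for each $a\in Y$, the image of $Y\setminus\{a\}$ is $(j-1)$-braced in $K/a$.
- For $j\ge1$, a set $X$ is *$j$-braced* if there is a unisolvent set $U$ of vertices such that $U\cup\{x\}$ is a $j$-clique for every $x\in X$.

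Subsets of $j$-braced sets are $j$-braced. The following facts are immediate by induction on $j$. Both properties persist when $K$ is enlarged. A $j$-clique is an $i$-clique for $1\le i\le j$. Whether $Y$ is a $j$-clique depends only on the cones that have at most $j+1$ vertices and contain a vertex of $Y$.

**Lemma 5 (doubling).** *Let $\Sigma$ be a complete finite fan or, if $j\ge1$, a triangulation of $\overline\Omega$. Let $K$ be a subfan whose vertices have complete links in $\Sigma$, and let $2^j\kappa\le D$. Assume that, for every $\sigma\in K$ with exactly $j$ vertices, every spline of degree at most $\kappa$ on $\Sigma/\sigma$ is a single form.*

*Then on each $j$-clique of $K$, and on each $j$-braced set, every spline $f$ on $\Sigma$ of degree $d\le2^j\kappa$ agrees with a form of degree $d$.*

*Proof.* For $j=0$ this is the hypothesis. Let $j\ge1$ and let $Y$ be a $j$-clique. Let $E_k$ be the space of restrictions to $Y$ of forms of degree $k$. For $a,b\in Y$ define $c_k(a,b)$ by
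$$f(\alpha a+\beta b)=\sum_{k=0}^d\binom dk c_k(a,b)\,\alpha^{d-k}\beta^k,\qquad\alpha,\beta\ge0 .$$
This is possible because $a$ and $b$ are equal or span an edge. Clearly
$$c_k(a,b)=c_{d-k}(b,a),\qquad c_k(a,a)=f(a).\tag{5}$$

*Claim: $c_k(a,\cdot)\in E_k$ for all $a\in Y$ and $k\le\min\{d,2^{j-1}\kappa\}$.*

Write $V=\mathbb Ra\oplus H$ and identify $H$ with $V/\mathbb Ra$. On the cones containing $a$, expand
$$f(ta+y)=\sum_{i=0}^dt^{d-i}f_i(y).$$
The equation of a wall containing $a$ involves only $y$. Hence $f_i$ is a spline of degree $i$ on $\Sigma/a$.

Write $b=t_ba+y_b$ for $b\in Y$. The pair $(\Sigma/a,K/a)$ satisfies the hypothesis with $j-1$ in place of $j$, and $\{y_b:b\ne a\}$ is $(j-1)$-braced. By induction, for each $i\le k$ there is a form $p_i$ of degree $i$ on $H$ with $f_i(y_b)=p_i(y_b)$ for all $b\ne a$. The equality also holds at $y_a=0$, provided we take $p_0$ to be the constant $f_0$. Comparing coefficients of $\beta^k$ in $f(a+\beta b)$ gives
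$$\binom dkc_k(a,b)=\sum_{i=0}^k\binom{d-i}{k-i}t_b^{\,k-i}p_i(y_b).$$
The right side is a form of degree $k$ in $b$. This proves the claim.

Now write $d=p+q$ with $0\le p,q\le2^{j-1}\kappa$. Choose a basis $(e_i)$ of $E_q$ and points $b_i\in Y$ with $e_i(b_k)=\delta_{ik}$. By the claim, $c_q(a,b)=\sum_ic_q(a,b_i)e_i(b)$. Setting $b=a$ and using (5), we obtain
$$f(a)=\sum_i c_p(b_i,a)\,e_i(a).$$
By the claim again, $c_p(b_i,\cdot)\in E_p$. Hence $f|_Y\in E_d$.

Finally, let $X$ be $j$-braced. Then $f$ agrees with a form on each $U\cup\{x\}$. Since $U$ is unisolvent, this form does not depend on $x$. ∎

## 4. Construction of the triangulation

We first show that a link can be enlarged without subdividing anything.

**Lemma 6 (lifting).** *Let $K$ be a finite fan or a periodic complex, and let $\sigma\in K$ be nonzero. Let $L$ be a finite fan containing $K/\sigma$ as an induced subfan. Then $K$ is induced in a finite fan, respectively a periodic complex, $K'$ with $K'/\sigma=L$.*

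*Explicitly, let $z$ be the sum of the vertices of $\sigma$. Lift the vertices of $K/\sigma$ to the corresponding vertices of $K$. Lift each other vertex $w$ of $L$ to $z+\varepsilon\tilde w$, where $\tilde w$ is a fixed preimage of $w$. Add to $K$ the resulting cones $\sigma*\eta$, $\eta\in L$, with their faces and, in the periodic case, their translates. Every sufficiently small $\varepsilon>0$ works.*

*Proof.* The vertices of $\eta$ are independent modulo $\operatorname{span}\sigma$, so $\sigma*\eta$ is simplicial. Projecting to $V/\operatorname{span}\sigma$ shows that
$$(\sigma*\eta)\cap(\sigma*\eta')=\sigma*(\eta\cap\eta').$$
This includes intersections with the old cones that contain $\sigma$.

Now let $\tau\in K$ not contain $\sigma$. Let $\eta_0$ be the face of $\eta$ spanned by its old vertices. Since $K/\sigma$ is induced in $L$, we have $\sigma*\eta_0\in K$. By the separation lemma for cones [10, §1.2], there is a linear form $\ell$ that vanishes at the common vertices of $\tau$ and $\sigma*\eta_0$, is negative at the other vertices of $\tau$, and is positive at the other vertices of $\sigma*\eta_0$.

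Since $\sigma\not\subset\tau$, we have $\ell(z)>0$. For small $\varepsilon$, the form $\ell$ is therefore positive at all new vertices. Hence $\tau$ and $\sigma*\eta$ meet in the face spanned by their common vertices, and $K'$ is a fan. A face of $\sigma*\eta$ with only old vertices is a face of $\sigma*\eta_0$, so $K$ is induced.

In the periodic case the new vertices represent points near the barycenter of $\sigma$. For small $\varepsilon$, each $\sigma*\eta$ thus has diameter less than $2$. Only finitely many $\tau$ need to be considered, and the simplices added at different translates of $\sigma$ are disjoint. ∎

The next lemma is a version of a classical extension theorem (see Bing [4]). We include a proof because we need it for fans and for periodic complexes.

**Lemma 7 (completion).** *Every finite fan or periodic complex $K$ is induced in a complete one.*

*Proof.* We use induction on $\dim V$, the case $V=0$ being trivial. At each vertex of $K$ in turn, modulo periods, complete the current link by induction and apply Lemma 6. We obtain $K_1$ in which $K$ is induced and every vertex of $K$ has a complete link.

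Let $O$ be the union of the relative interiors of those cones of $K_1$ that have a vertex in $K$. Each such cone has a complete link, so $O$ is open. Every cone of $K_1$ is uniquely of the form $\sigma*\beta$, where $\sigma\in K$ and $\beta$ has no vertex in $K$. Either factor may be zero.

Choose a complete fan, respectively a complete periodic complex, $A$ in which every cone of $K_1$ is a union of cones. For instance, cut by finitely many hyperplanes and subdivide barycentrically. In the periodic case, do this in a period cube with an arrangement symmetric in the midplanes of the cube, so that opposite facets match.

The cones of $A$ disjoint from $O$ form a subfan $A'$. It covers the complement of $O$ and contains a subdivision of every $\beta$. Now take
$$A'\cup\{\sigma*\eta:\ \sigma*\beta\in K_1\text{ as above},\ \eta\in A',\ \eta\subset\beta\}.$$
This collection is closed under faces, and the relative interiors of its members partition the space. It is therefore a complete fan or a complete periodic complex, and $K$ is induced in it. ∎

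**Lemma 8 (bracing).** *Let $\dim V=j+3$, and let $L$ be a finite fan in $V$ whose cones have at most $j+1$ vertices. Then $L$ is induced in a finite fan $K$, with the same bound on its cones, in which the vertex set of $L$ is $j$-braced.*

*Proof.* For $j=0$ take $K=L$. Let $j\ge1$. Add new vertices one at a time. Choose each new vertex $u$ outside all subspaces spanned by at most $j+2$ earlier vertices, and join it by an edge to every earlier vertex.

Each step gives a fan. Indeed, suppose $\alpha u+\beta v$, with $\alpha>0$, lay in an earlier cone. Then $u$ would lie in the span of at most $j+2$ earlier vertices. Also, two edges $u*v$ and $u*v'$ meet only in the ray of $u$, because $u\notin\operatorname{span}(v,v')$.

By choosing sufficiently many new vertices generically, we make their set $U$ unisolvent. The fan $L$ is induced in the resulting fan $L_1$.

Now take the vertices $a$ of $L_1$ in turn. The current link of $a$ lies in a space of dimension $j+2$, and its cones have at most $j$ vertices. By induction it is induced in a fan with the same bound in which its vertex set is $(j-1)$-braced. Lift that fan by Lemma 6. The added cones have at most $j+1$ vertices. At the end, $U\cup\{x\}$ is a $j$-clique for every vertex $x$ of $L$. ∎

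**Lemma 9 (stacked links).** *Let $j\ge1$. Let $K$ be a finite fan in a space $V$ of dimension $j+3$, or a periodic complex in $\mathbb R^{j+2}$, whose cones have at most $j+1$ vertices. Then $K$ lies in a complete $\Sigma$ such that $\Sigma/\sigma$ is stacked for every $\sigma\in K$ with $j$ vertices.*

*Proof.* Here $\sigma$ and $\tau$ denote cones of $K$ with $j$ and $j+1$ vertices, respectively. In the periodic case all choices are made periodically. The link $K/\sigma$ consists of finitely many rays in a three-dimensional space, one for each $\tau\supset\sigma$. Call them *marked*.

*Step 1: separate the marked rays.* For each $\sigma$, choose a stacked fan $\Lambda_\sigma$ in which the marked rays lie in the interiors of distinct triangles. To do so, start with a complete four-ray fan whose edges avoid the marked rays. If a triangle contains two marked rays, split it so that a new edge crosses the segment between them and no new edge contains a marked ray. Each such split reduces the number of unseparated pairs.

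*Step 2: surround each $\tau$ by three maximal cones.* Let $N=V/\operatorname{span}\tau$, a plane. For $\sigma\subset\tau$, let $t\in V/\operatorname{span}\sigma$ be the image of the remaining vertex of $\tau$. Choose an affine plane through $t$ that cuts the cone of $\Lambda_\sigma$ containing $t$ in an ordinary triangle $ABC$. Projection along $t$ identifies this plane with $N$ and sends $t$ to $0$. The rays toward $A,B,C$ divide $N$ into three sectors.

Choose a triangle $w_1w_2w_3$ in $N$ with $0$ in its interior. Require that, for every $\sigma\subset\tau$, the vectors $w_2-w_1$ and $w_3-w_1$ lie in a common open sector. A thin triangle achieves this, since only finitely many directions must be avoided.

Apply Lemma 6 at $\tau$ to the complete fan with rays $w_1,w_2,w_3$. This creates vertices $x_1,x_2,x_3$ and does not change the link of any other $\tau$.

In the triangle $ABC$, the vertex $x_i$ appears at $\varepsilon w_i+O(\varepsilon^2)$. For small $\varepsilon$, the triangle $x_1x_2x_3$ lies inside $ABC$ and has $t$ in its interior. Moreover, if $ABC$ is split at $x_1$, then $x_2$ and $x_3$ lie in the interior of the same piece, say $x_1AB$.

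*Step 3: extend each link to a stacked fan.* Label $x_2,x_3$ so that $x_2$ is at least as close to the line $AB$ as $x_3$ is. Split $ABC$ at $x_1$, and then split $x_1AB$ at $x_2$. The point $x_3$ lies neither in the closed triangle $x_2AB$ nor on the line $x_1x_2$. It is therefore interior to $x_1x_2A$ or to $x_1x_2B$. Splitting there at $x_3$ creates the triangle $x_1x_2x_3$. Split that triangle at $t$.

Doing this for all marked rays turns $\Lambda_\sigma$ into a stacked fan $\Lambda'_\sigma$. After Step 2, the link of $\sigma$ is exactly the union of the split triangles $x_1x_2x_3$. It is an induced subfan of $\Lambda'_\sigma$, because these triangles lie inside distinct triangles of $\Lambda_\sigma$.

*Step 4: lift and complete.* Lift each $\Lambda'_\sigma$ by Lemma 6. All triangles at marked rays are already present. Hence the only vertices of $K$ in a cone added at $\sigma$ are vertices of $\sigma$, and the links of the other cones $\sigma'$ do not change. Finally apply Lemma 7. The links $\Lambda'_\sigma$ are already complete, so they remain unchanged. ∎

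## 5. Proof of Theorem 1

**A periodic triangulation.** For each $z\in\mathbb Z^n$, choose a finite unisolvent set $U_z$ of points within distance $1/4$ of $z$. Make the choice periodic under $10\mathbb Z^n$. Since $n\ge3$, a generic choice has the property that any four or fewer of these points at mutual distances less than $4$ are affinely independent.

Whenever $|z-z'|=1$, join all pairs of points of $U_z\cup U_{z'}$ by edges. These edges have length at most $3/2$ and meet only at common endpoints. They form a periodic complex.

At each vertex of this graph in turn, modulo periods, apply Lemma 8 with $j=n-3$ to the current link, and lift the result by Lemma 6. We obtain a periodic complex $K$ of dimension at most $n-2$ in which every $U_z\cup U_{z'}$ with $|z-z'|=1$ is an $(n-2)$-clique.

By Lemma 9, $K$ lies in a periodic triangulation $\mathcal T$ of $\mathbb R^n$ such that $\mathcal T/\sigma$ is stacked for every $\sigma\in K$ with $n-2$ vertices.

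**The meshes.** Let $h=1/M$. The intersections of the simplices of $\mathcal T$ with the faces of $[0,M]^n$, including the cube itself, form a complex of convex polytopes. Triangulate it without new vertices [18, Proposition 2.9] and scale by $h$. Call the result $\mathcal T_h$.

Simplices of $h\mathcal T$ inside the cube are unchanged. Before scaling, only finitely many simplices occur up to translation, independently of $M$. Hence $(\mathcal T_h)$ is regular.

**Locking.** Let $K_h$ consist of the simplices of $hK$ in $\Omega$ at distance greater than $2h$ from $\partial\Omega$. Their links in $\mathcal T_h$ equal their links in $h\mathcal T$. For $M\ge11$ put
$$Z_h=\bigcup_{z\in\{5,\dots,M-5\}^n}hU_z .$$
For neighboring $z,z'$ in this range, $h(U_z\cup U_{z'})$ is an $(n-2)$-clique of $K_h$.

Let $f\in S_d^r(\mathcal T_h)$ with $d\le2^{n-2}\rho$. By Lemma 4, we may apply Lemma 5 with $j=n-2$ and $\kappa=\rho$. Thus $f$ agrees with an element of $P_d$ on each of these cliques. Two cliques that share a set $hU_z$ give the same polynomial, by unisolvence. The grid of indices $z$ is connected, so $f$ agrees with one polynomial on all of $Z_h$.

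**Proof of (1).** Let $u\in C(\overline\Omega)$ and $W=P_d+\mathbb Ru$. This space is finite-dimensional, so its unit ball is equicontinuous. For $f\in S_d^r(\mathcal T_h)$, let $p\in P_d$ agree with $f$ on $Z_h$. Then
$$\|u-f\|_\infty\ge\max_{Z_h}|u-p|\ge(1-o(1))\|u-p\|_\infty,$$
uniformly in $f$. Since $P_d\subset S_d^r(\mathcal T_h)$, this proves (1).

**Proof of (2).** Both sides are Lipschitz functions of $u\in L^1$, so we may assume that $u$ is continuous on $\overline\Omega$. Divide $\Omega$ into cubes of side $h$. For each cube, choose a point $x\in Z_h$ within $Ch$ of it and an $n$-simplex $T_x\ni x$. Each simplex is chosen a bounded number of times.

Equivalence of norms on $P_d$ gives $h^n|f(x)-u(x)|\le C\|f-u(x)\|_{L^1(T_x)}$. Summing, and using the uniform continuity of $u$, we obtain
$$h^n\sum_x|p(x)-u(x)|\le C\|f-u\|_{L^1}+o(1).$$
By equicontinuity of the unit ball of $W$, the left side is at least $\frac12\|p-u\|_{L^1}$ for small $h$, uniformly in $p$. This proves (2) and completes (a).

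**Proof of (b).** Being a clique or a stacked link amounts to a combinatorial condition together with finitely many open conditions on nearby vertices. These are unisolvence and the requirement that each splitting ray be interior to its triangle. Up to translation and scaling, only finitely many such conditions occur. For small $\delta$ they survive all displacements of size at most $\delta h$, and the displaced meshes still form a regular sequence. The proof of (a) applies with the displaced sets $Z_h$.

The sequence $(\mathcal T_h^A)$ is regular, and $\mathcal T_h^A$ contains $K_h$. If $\sigma$ has $n-2$ vertices, the Alfeld split of an $n$-simplex containing $\sigma$ splits the corresponding triangle of its link into three. Stacked links therefore remain stacked, and the proof of (a) applies again.

**Proof of (c).** Such a refinement contains the $j$-skeleton of $K_h$, in which the sets $h(U_z\cup U_{z'})$ are $j$-cliques. On any complete fan, a spline of degree at most $r$ is a single form, because its jumps are divisible by forms of degree $r+1$. Apply Lemma 5 with $\kappa=r$ and conclude as before. ∎

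The same construction gives a lower bound in algebraic spline theory.

**Corollary 10.** *For $n\ge4$ there is a complete simplicial fan in $\mathbb R^n$ whose module of $C^r$ splines has a minimal generator of degree greater than $2^{n-3}\rho$. In particular, its Castelnuovo–Mumford regularity exceeds $2^{n-3}\rho$.*

*Proof.* Apply Lemmas 8 and 9 with $j=n-3$ to two opposite rays $\pm a$. By Lemmas 4 and 5, splines of degree $d\le2^{n-3}\rho$ satisfy $f(-a)=(-1)^{\deg f}f(a)$. So do all homogeneous elements of the submodule they generate.

Let $\ell_i$ be the equations of the walls opposite $a$ in the maximal cones containing $a$. The spline equal to $\prod_i\ell_i^s$ on these cones and zero elsewhere is nonzero at $a$ and zero at $-a$. It is therefore not in that submodule. ∎

## 6. The upper bounds

We attach a polynomial to each face of the mesh, in order of increasing dimension. The saving over $2^nr+1$ comes from adapting the conditions on a wall to both adjacent simplices, as in the planar theory [6, 8]. The next lemma does this with no degeneracy at singular configurations.

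For integers $a\ge0$, put $e(a)=\min\{s,\max\{0,3r+2-2a\}\}$.

**Lemma 11.** *There are forms $g_a(x,y)$ of degree $a$, with $g_a(x,0)=x^a$, such that for every $\gamma\in\mathbb R$,*
$$y^{e(a)}g_a(x,\gamma y)\in(x^s,y^s)\cap\big((x+\gamma y)^s,y^s\big).$$

*Proof.* If $a<s$, then $e(a)=s$, and we take $g_a=x^a$. If $a\ge2s$, take $g_a=x^{a-s}(x+y)^s$.

Otherwise put $k=a-s$, so that $0\le k<s$. By counting dimensions, there are polynomials $A,B$ of degree at most $k$, not both zero, such that $A(z)-z^sB(z)$ vanishes to order $2k+1$ at $1$. This polynomial is nonzero because $k<s$.

If $A(1)=0$, then $B(1)=0$. Dividing $A$ and $B$ by $z-1$ then gives a nonzero polynomial with at most $2k$ monomials that vanishes to order $2k$ at $1$. This contradicts (4).

We may therefore normalize $A(1)=1$ and set $g_a=x^aA(1+y/x)$. This form is divisible by $x^s$. It is congruent to $(x+y)^sx^kB(1+y/x)$ modulo $y^{2k+1}$. Replace $y$ by $\gamma y$ and note that $e(a)+2k+1\ge s$. ∎

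### Proof of Theorem 2

Let $R_d$ be the space of forms of degree $d$ on $\mathbb R^{n+1}$. For a face $\sigma$, let $I_\sigma$ be the ideal generated by the linear forms vanishing on $\sigma$. We include the empty face, of codimension $n+1$. Write $\sigma\prec\tau$ if $\sigma$ is obtained by deleting one vertex of $\tau$. For each nonempty face $\tau$, fix an $n$-simplex $T_\tau\supset\tau$.

**Bases and subspaces.** For each nonempty $\tau$ we define a basis $\mathcal B_\tau$ of $R_d$. For each $\sigma\prec\tau$ we define a subspace $J_{\sigma\tau}$ spanned by part of that basis.

Suppose first that $\tau$ is not a wall. Let $\mathcal B_\tau$ be the monomials of degree $d$ in the barycentric coordinates of $T_\tau$. With $c=\operatorname{codim}\sigma$, put
$$J_{\sigma\tau}=I_\sigma^{q_c}\cap R_d,\qquad q_1=s,\qquad q_c=2^{c-3}(3r+1)+1\quad(c\ge3).$$
The hypothesis on the degree is $d\ge q_{n+1}$. It gives $J_{\emptyset v}=R_d$ for each vertex $v$.

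Now let $\tau=F$ be a wall. Denote the barycentric coordinates of $T_F$ by $x_1,\dots,x_n,y$, with $y=0$ on $F$. If $F$ lies in a second $n$-simplex, the barycentric coordinates of that simplex are $x_i+\gamma_iy$ and a multiple of $y$. Otherwise put $\gamma_i=0$. Let $\mathcal B_F$ consist of the forms
$$b_{\alpha l}=y^l\prod_{i=1}^ng_{\alpha_i}(x_i,\gamma_iy),\qquad|\alpha|+l=d .$$
Each $b_{\alpha l}$ equals $x^\alpha y^l$ plus multiples of monomials $x^{\alpha'}y^{l'}$ with $\alpha'\le\alpha$ componentwise and $\alpha'\ne\alpha$. Hence $\mathcal B_F$ is a basis, and the inverse change of basis has the same triangular form. For $\sigma_i=F\cap\{x_i=0\}$ put
$$J_{\sigma_iF}=\operatorname{span}\{b_{\alpha l}:l\ge e(\alpha_i)\}.$$

**Compatibility.** For distinct $\sigma,\sigma'\prec\tau$ and $\eta=\sigma\cap\sigma'$, we claim that
$$J_{\eta\sigma}\subset J_{\sigma\tau}+J_{\sigma'\tau}.\tag{6}$$

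If $\tau$ is an $n$-simplex, this follows from Lemma 11, on whichever side of the wall $\sigma$ the simplex $\tau$ lies.

If $\operatorname{codim}\tau\ge2$, it follows from $I_\eta=I_\sigma+I_{\sigma'}$ and $q_{c+1}=2q_c-1$.

If $\tau$ is a wall, say $\sigma=\sigma_1$ and $\sigma'=\sigma_2$. Then $J_{\eta\sigma}$ is spanned by the monomials $x^\alpha y^l$ with $\alpha_1+\alpha_2+l\ge3r+2$. By triangularity it is also spanned by the $b_{\alpha l}$ satisfying this inequality. If $\alpha_1\ge\alpha_2$, then $l\ge3r+2-2\alpha_1$, so $b_{\alpha l}\in J_{\sigma\tau}$. Otherwise $b_{\alpha l}\in J_{\sigma'\tau}$ by the same argument. This proves (6).

**The operator.** Let $p_\tau\in R_d$ be the $L^2(T_\tau)$ projection of $u$ onto $P_d$. It is defined for all $u\in L^1$. Starting with $f_\emptyset=0$, we construct $f_\tau\in R_d$ in order of increasing dimension so that
$$f_\tau-f_\sigma\in J_{\sigma\tau}\quad\text{whenever }\sigma\prec\tau.\tag{7}$$

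Let $b\in\mathcal B_\tau$. If $b\notin J_{\sigma\tau}$ for some $\sigma\prec\tau$, give $f_\tau$ the same $b$-coefficient as $f_\sigma$. Otherwise give it the $b$-coefficient of $p_\tau$. The first rule does not depend on the choice of $\sigma$, because (6) and the induction hypothesis give
$$f_\sigma-f_{\sigma'}=(f_\sigma-f_\eta)-(f_{\sigma'}-f_\eta)\in J_{\sigma\tau}+J_{\sigma'\tau}.$$
Thus (7) holds.

Define $Qu=f_T$ on each $n$-simplex $T$. If $T$ and $T'$ share a wall $F$, then $f_T-f_{T'}\in I_F^s$ by (7). Hence $Qu\in S_d^r(\mathcal T)$.

**The estimate.** The polynomial $f_T$ depends only on $u|_{\omega_T}$. If $u$ equals a polynomial $\pi\in P_d$ on $\omega_T$, then $f_\tau=\pi$ for every nonempty face $\tau$ of $T$, by induction.

By shape regularity, the simplices in $\omega_T$ have comparable diameters and the numbers $\gamma_i$ are bounded. The triangular changes of basis above, and their inverses, have entries that are polynomials in the $\gamma_i$. All changes of basis between the $\mathcal B_\tau$, $\tau\subset T$, are therefore uniformly bounded. It follows that
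$$\|Qu\|_{L^p(T)}\le C\|u\|_{L^p(\omega_T)}.$$
With the inverse inequality, this gives for every $\pi\in P_d$
$$|u-Qu|_{W^{k,p}(T)}\le|u-\pi|_{W^{k,p}(T)}+Ch_T^{-k}\|u-\pi\|_{L^p(\omega_T)}.$$
The Bramble–Hilbert lemma on element patches [9, 19] now yields (3). ∎

For $u\in C_c^\infty$ and a sufficiently fine mesh, $Qu$ has compact support. By density and Céa's lemma, the Galerkin method in $S_d^{m-1}(\mathcal T_h)\cap H_0^m$ for $(-\Delta)^m$ therefore converges in this range of degrees. There is no conflict with [12], since $\mathcal B_F$ depends on both simplices adjacent to $F$.

### Proof of Theorem 3

Clearly 2 implies 1. For $r=1$ we have $\rho=2$, so Theorem 1(b) shows that 1 implies 3. Elements of degree $2^{n-1}+1$ are constructed in [17]. We give a short direct proof that 3 implies 2.

Run the preceding construction on all faces up to and including the walls. This time use monomial bases throughout, with $J_{\sigma\tau}=I_\sigma^{q_c}\cap R_d$ and $q_c=2^{c-2}+1$ for $c\ge2$. Again $q_{c+1}=2q_c-1$ and $d\ge q_{n+1}$, so the construction goes through.

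Fix $T$ with barycentric coordinates $\lambda_0,\dots,\lambda_n$. Let $f_i$ be the form attached to the wall $\lambda_i=0$. By (7), $f_i-f_k\in(\lambda_i,\lambda_k)^2$. Hence the coefficients of $\lambda^\alpha$ in $f_i$ and $f_k$ agree whenever $\alpha_i+\alpha_k\le1$.

Define $g\in R_d$ by taking its coefficient of $\lambda^\alpha$ from $f_i$ if $\alpha_i=0$, and from $p_T$ if no entry of $\alpha$ is zero. This is consistent. Every monomial of $f_i-g$ with $\alpha_i\le1$ then has all its exponents positive. Therefore
$$f_i\equiv g+w_i\,\lambda_0\cdots\lambda_n\pmod{\lambda_i^2}$$
for a unique form $w_i$ of degree $d-n-1$ that does not involve $\lambda_i$.

The pieces of the Alfeld split are $T_k=\{\lambda_k=\min_l\lambda_l\}$. On $T$, put
$$\phi_i=\int_0^{\min_l\lambda_l}\ \prod_{l\ne i}(\lambda_l-t)\,dt .$$
This is a form of degree $n+1$ on each piece. For $k\ne k'$, the integrand vanishes at $t=\lambda_k$ or at $t=\lambda_{k'}$. The forms on $T_k$ and $T_{k'}$ therefore differ by a multiple of $(\lambda_k-\lambda_{k'})^2$, and so $\phi_i\in C^1(T)$. On $T_k$ we have
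$$\phi_i\equiv\delta_{ik}\,\lambda_0\cdots\lambda_n\pmod{\lambda_k^2}.$$

Set $Qu=g+\sum_iw_i\phi_i$ on $T$. Then $Qu\equiv f_k$ modulo $\lambda_k^2$ on $T_k$, so $Qu\in S_d^1(\mathcal T^A)$. As before, $Q$ is local, reproduces $P_d$, and is uniformly bounded in $L^p$. This gives (3). ∎

## 7. What remains open

On unsplit meshes our bounds on $d_{\rm conv}-1$ and $d_{\rm opt}-1$ differ by a factor of $2$ for odd $r$, and by at most $7/3$ in general. We have not determined the exact values. For example, when $n=3$ and $r=1$ we obtain $5\le d_{\rm conv}\le d_{\rm opt}\le9$.

The shape-regularity constant in Theorem 1 is independent of $h$, but it depends on $n$ and $r$, and we have not estimated it. The theorem does not exclude lower degrees on restricted classes of meshes.
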